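\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\title{An entropy recursion for $k$-plane maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gra}{\mathcal{G}}
\newcommand{\ma}{\mathcal{M}}
\newcommand{\na}{\mathcal{N}}
\newcommand{\spa}{\mathop{\mathrm{span}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{conj}{Conjecture}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Bourgain and Oberlin proved that a subset of $\R^d$ containing a $k$-plane in every direction has positive measure when $d-k<(1+\sqrt2)^{k-1}$. We extend this range to $d-k<(3.481\ldots)^{k-O(\sqrt k)}$, and bound the associated maximal operator on $L^p$.
\end{abstract}

\maketitle

\section{Introduction}

Write $G(d,k)$ for the Grassmannian of $k$-dimensional subspaces of $\R^d$, and $\gra$ for its invariant probability measure. By a $(d,k)$ set we mean a measurable subset of $\R^d$ in which every $L\in G(d,k)$ has a translate. Such a set can be null when $k=1$. It is expected that this never happens when $k\ge2$.

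Two maximal operators govern the problem. For $0<\delta\le1$ let $L_\delta(a)$ be the $\delta$-neighborhood of $(a+L)\cap B(a,\frac12)$, and put
\[
\na^kf(L)=\sup_{a\in\R^d}\int_{a+L}|f|,\qquad
\ma^k_\delta f(L)=\sup_{a\in\R^d}\frac1{|L_\delta(a)|}\int_{L_\delta(a)}|f| .
\]
In estimates for $\na^k$ the function $f$ is always continuous and supported in the unit ball. The estimate of interest is
\begin{equation}\label{N}
\|\na^kf\|_{L^p(G(d,k))}\lesssim\|f\|_{L^p(\R^d)} .
\end{equation}
By monotone convergence it extends to characteristic functions of open subsets of the ball. Hence \eqref{N} for a single $p<\infty$ implies, after scaling, that $(d,k)$ sets have positive measure.

\begin{conj}\label{conj}
If $2\le k<d$, then \eqref{N} holds for all $p>\frac dk$.
\end{conj}

Positive measure was established by Marstrand \cite{mar} for $(d,k)=(3,2)$, by Falconer \cite{fa} for $k>\frac d2$, and by Bourgain \cite{bg} for $d-k\le2^{k-1}$. Bourgain's argument gives a large unspecified $p$. In \cite{o1}, Oberlin proved \eqref{N} for $p>\frac{d-3}{2+j}+1$ whenever
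\begin{equation}\label{old}
d-k<\tfrac76\,2^{k-j-1},\qquad 0\le j\le k-4,
\end{equation}
and in \cite{o2} he lowered the exponent to $p\ge\frac{d-1}{2+j}$. In \cite{o3} he converted the basic iteration of Katz and Tao \cite{kt} into an estimate for the x-ray transform, and obtained positive measure for
\[
d-k<(1+\sqrt2)^{k-1}.
\]
To our knowledge the base $1+\sqrt2$ has not been improved since. Later Kakeya maximal estimates such as \cite{hrz} can be inserted at the first step of these recursions, but this does not change the base. The same is true of the recent progress in low dimensions that began with \cite{wz}.

Somewhat more is known about Minkowski dimension. Let
\[
\rho=2.48119\ldots\quad\text{be the largest root of}\quad \rho^3-2\rho^2-2\rho+2=0,
\]
so that $\frac{\rho}{\rho-1}=1.675\ldots$ is the sum-difference exponent given by the advanced iteration in \cite{kt}. Pohoata and Zakharov \cite{pz} showed that sets containing a unit $k$-disc in every direction have Minkowski dimension at least $d-d\rho^{-k}$.

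Each of the bases $2$, $1+\sqrt2$ and $\rho$ is the constant in an inequality for lines, which is applied once for each dimension of the plane. We show that planes do better than this: the base can be increased by one. Define
\begin{equation}\label{r}
r(C,m,s)=1+\frac{C-\frac1m}{1+\frac{(C-1)(m-1)}{2s}},\qquad
\Lambda_k=\prod_{s=1}^k\ \max_{m\in\{1,2,\ldots\}}r(\rho,m,s).
\end{equation}
The choice $m=1$ shows that every factor is at least $\rho$. The choice $m=\lceil\sqrt s\,\rceil$ shows that the $s$-th factor is $1+\rho-O(s^{-1/2})$. Thus
\[
\Lambda_k\ge\rho^k\qquad\text{and}\qquad \Lambda_k=(1+\rho)^{k-O(\sqrt k)} .
\]

\begin{thm}\label{main}
Let $2\le k<d$.
\begin{enumerate}
\item[(i)] If $d-k<\Lambda_{k-1}$, then \eqref{N} holds for all sufficiently large $p$. In particular, every $(d,k)$ set has positive measure.
\item[(ii)] For each $b\in(2,1+\rho)$ there is a $c>0$, depending only on $b$, with the following property. If $d\le c\,b^{k-j}$ for some integer $j\ge0$, then \eqref{N} holds for all $p\ge\frac{d-1}{2+j}$.
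\end{enumerate}
\end{thm}

Part (ii) retains the exponents of \cite{o2} while replacing the base $2$ in \eqref{old} by any number below $3.481\ldots$. The table gives the largest $d$ for which positive measure follows from each result.
\[
\begin{array}{l|rrrrr}
k&4&5&6&7&8\\ \hline
\text{\cite{o1}, \cite{o2}}&13&23&43&81&157\\
\text{\cite{o3}}&18&38&88&204&486\\
\text{Theorem \ref{main}}&19&47&122&327&903
\end{array}
\]
We still need $k\gtrsim\log d$, so Conjecture \ref{conj} remains open.

Theorem \ref{main} is deduced, by Bourgain's $L^2$ argument, from a bound for $\ma^k_\delta$.

\begin{thm}\label{plates}
Let $1\le k<d$. The estimate
\begin{equation}\label{M}
\|\ma^k_\delta f\|_{L^p(G(d,k))}\lesssim\delta^{-\frac\alpha p}\|f\|_{L^p(\R^d)}
\end{equation}
holds in each of the following cases:
\begin{enumerate}
\item[(i)] $\alpha>(d-k)/\Lambda_k$ and $p$ is sufficiently large;
\item[(ii)] $\alpha=Ad\,b^{-k}$ and $p\ge Ad$, where $b\in(2,1+\rho)$ and $A$ is sufficiently large in terms of $b$ alone.
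\end{enumerate}
\end{thm}

By the usual argument (see \cite[Lemma 2.15]{bg} and \cite{o2}), it follows that $(d,k)$ sets have Hausdorff dimension at least
\[
d-\frac{d-k}{\Lambda_k}.
\]
This improves on the bound $d-(d-k)(1+\sqrt2)^{-k}$ of \cite{o3}, and it exceeds the Minkowski bound of \cite{pz}. For $k=1$ the dimension estimate is not new: as reported in \cite{tao}, Bloom observed that it follows from \cite{kt} and recent bounds in Szemer\'edi's theorem.

We work with entropy, as do Green and Ruzsa \cite{gr}, and we condition on the directions of the plane one at a time, as in \cite{pz}. The inequality for lines that we need is proved in Section \ref{lines}; it adapts the advanced iteration of Katz and Tao to random real slopes. The new step is in Section \ref{recursion}. There we apply this inequality to $m$ lines through a common point, merged into a single line by conditioning on the differences of their directions. The common point is counted once instead of $m$ times, and this is what adds one to the base. The step works only if the $m$ directions are almost independent. We prove that they are, by comparing them with those directions of the plane that the recursion has not yet used. This use of conditionally independent copies is in the spirit of the non-Shannon information inequalities of Zhang and Yeung \cite{zy} and Mat\'u\v s \cite{mat}.

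\section{Preliminaries}

Constants implied by $\lesssim$ may depend on $d$, $k$ and the exponents. In Sections \ref{recursion} and \ref{lines}, constants implied by $O(\cdot)$ depend only on the parameters $C$ and $m$; in particular they are independent of $d$ and $k$.

Let $\gamma(x)=\prod_i\frac1{\pi(1+x_i^2)}$ be the Cauchy density on $\R^N$. If the random vector $X$ has conditional density $f(\cdot\,|W)$ given $W$, set
\[
K(X|W)=\E\log\frac{f(X|W)}{\gamma(X)}\in[0,\infty],
\]
and otherwise set $K(X|W)=\infty$. If $X$ has a finite logarithmic moment, that is $\E\log(1+|X|)<\infty$, set
\[
D(X|W)=K(X|W)+\E\log\gamma(X)\in(-\infty,\infty].
\]
Thus $D$ is the negative of differential entropy, and
\begin{equation}\label{DK}
\E\log\gamma(X)\le D(X|W)\le K(X|W).
\end{equation}
If $X$ takes values in $E$, then $D(X)\ge-\log|E|$, with equality for the uniform distribution.

We write $I$ for mutual information and use the following standard facts freely; see \cite{gray}. Both $D$ and $K$ satisfy
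\begin{align*}
D(X,X'|W)&=D(X|W)+D(X'|X,W),\\
D(X|Z,W)&=D(X|W)+I(X;Z|W).
\end{align*}
So both increase under conditioning. Both are also superadditive, meaning that $D(X,X'|W)\ge D(X|W)+D(X'|W)$, with equality under conditional independence. Since $K\ge0$,
\begin{equation}\label{IK}
I(X;Z|W)\le K(X|Z,W).
\end{equation}
Mutual information obeys the chain rule and the data processing inequality. If $X_1,\ldots,X_m$ are independent given $(Z,W)$, then
\begin{equation}\label{Isub}
I(Z;X_1,\ldots,X_m|W)\le\sum_iI(Z;X_i|W).
\end{equation}

The next lemma controls all of our Jacobians.

\begin{lem}\label{rational}
Let $T$ be a random vector in $\R^N$ with $\tau=1+K(T)<\infty$. The following hold with constants depending only on the rational functions involved.
\begin{enumerate}
\item[(a)] If $R$ is a nonzero rational function, then $\E\big|\log|R(T)|\big|=O(\tau)$.
\item[(b)] Let $M$ be an invertible $n\times n$ matrix of rational functions, and let $X\in(\R^d)^n$ have a finite logarithmic moment. Then
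\[
D(M(T)X|T,W)=D(X|T,W)+O(d\tau).
\]
\item[(c)] If $T=(S,U)$ and the map $(S,U)\mapsto(S,U')$ is birational, then
\[
K(U'|S,W)=K(U|S,W)+O(\tau).
\]
\end{enumerate}
\end{lem}

\begin{proof}
If $P$ is a nonzero polynomial, then $|P|^{\epsilon}$ and $|P|^{-\epsilon}$ are integrable against $\gamma$ for small $\epsilon>0$. For the negative power, factor $P$ in its last variable, use H\"older's inequality and the bound $\sup_{z\in\mathbb C}\int|t-z|^{-1/2}\gamma(t)\,dt<\infty$, and apply induction to the leading coefficient. By Cauchy--Schwarz the same integrability holds for $R$. Jensen's inequality gives
\[
\epsilon\,\E\big|\log|R(T)|\big|\le K(T)+\log\int\big(|R|^\epsilon+|R|^{-\epsilon}\big)\gamma,
\]
which proves (a).

By a change of variables, the two entropies in (b) differ by $d\,\E\log|\det M(T)|$. Those in (c) differ by the expected logarithm of $\gamma(U')|\det\partial_UU'|/\gamma(U)$, which is the absolute value of a nonzero rational function of $T$. In both cases (a) applies.
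\end{proof}

Part (a) also shows that every vector constructed below has a finite logarithmic moment.

Call a number $C\ge2$ \emph{admissible} if there is a constant $A_C$ such that, for every $d$,
\begin{equation}\label{adm}
C\,D(x+uy\,|\,u)\le D(x,y)+(C-2)D(y)+A_C\,d\,\big(1+K(u|x,y)\big)
\end{equation}
for all random $x,y\in\R^d$ and $u\in\R$ for which $x,y$ have finite logarithmic moments and $D(x,y)$ and $K(u|x,y)$ are finite. We may condition every term of \eqref{adm} on a further random vector, by applying it to the conditional laws and integrating. We prove in Proposition \ref{KT} that every $C\in[2,\rho)$ is admissible.

\section{A recursive entropy bound}\label{recursion}

In the following proposition one should think of $Y_1,\ldots,Y_k$ as spanning a random plane, and of $x$ as a random point of our set on that plane.

\begin{prop}\label{step}
Let $C$ be admissible, let $m$ be a positive integer, and let $\ell\ge1$. Let $x\in\R^d$, $Y=(Y_1,\ldots,Y_k)\in(\R^d)^k$ and $u_1,\ldots,u_k\in\R$ be random, with finite logarithmic moments and $D(x|Y)<\infty$. Assume that
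\begin{enumerate}
\item[(a)] the joint law is invariant under permutations of the pairs $(Y_i,u_i)$;
\item[(b)] $(x+u_iY_i,Y)$ has the same law as $(x,Y)$ for each $i$;
\item[(c)] the $u_i$ are independent given $(x,Y)$, and $K(u_i|x,Y)\le\ell$;
\item[(d)] $K(Y)\le\ell$.
\end{enumerate}
Then the numbers $h_j=D(x|Y_1,\ldots,Y_j)$ satisfy
\[
r(C,m,k-j)\,h_j\le h_{j+1}+O(d\ell),\qquad 0\le j<k.
\]
\end{prop}

For $m=1$ the ratio is $C$, as in the earlier recursions. For $1\ll m\ll k-j$ it is close to $C+1$. We first show how the proposition yields the maximal estimate.

\begin{proof}[Proof of Theorem \ref{plates}]
Choose $C\in[2,\rho)$ and integers $m_1,\ldots,m_k$ with $r(C,m_s,s)\ge2$, and put $\Lambda=\prod_{s=1}^kr(C,m_s,s)$. Let $A_0$ be the largest of the constants in Proposition \ref{step} for the pairs $(C,m_s)$, and put $p_0=2A_0d+1$. We claim that for bounded Borel sets $E$ and $0<\lambda<1$,
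\begin{equation}\label{rwt}
|E|\gtrsim\delta^{\frac{d-k}\Lambda}\lambda^{p_0}\,\gra(F),\qquad\text{where } F=\{\ma^k_\delta\chi_E>\lambda\}.
\end{equation}
This extends to unbounded $E$ by monotone convergence. Interpolation with the $L^\infty$ bound then gives \eqref{M} for $p>p_0$ and $\alpha\ge(d-k)/\Lambda$.

For (i), let the $m_s$ attain the maxima in \eqref{r} and take $C$ close to $\rho$. For (ii), choose $C,m,s_0$, depending only on $b$, such that $r(C,m,s)\ge b$ for $s>s_0$. Take $m_s=m$ for $s>s_0$ and $m_s=1$ otherwise. Then $\Lambda\ge b^{k-s_0}$ and $A_0$ depends only on $b$. So both parts follow from \eqref{rwt}.

To prove \eqref{rwt}, suppose $\gra(F)>0$. The union of $\lceil1/\gra(F)\rceil$ independent random rotations of $F$ has expected measure at least $1-e^{-1}$. Replacing $E$ by a suitable union of that many rotations of itself, we may therefore assume $\gra(F)\ge\frac12$. For $L\in F$ let $a_L$ be the first point of a fixed dense sequence for which the set $E_L=E\cap L_\delta(a_L)$ has measure greater than $\lambda|L_\delta(a_L)|$.

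Let $Y$ be a standard Gaussian vector in $(\R^d)^k$, conditioned on the event that $L=\spa(Y_1,\ldots,Y_k)$ lies in $F$. Given $Y$, let $x$ be uniform on $E_L$. Given $(x,Y)$, let the $u_i$ be independent and uniform on the sets
\[
S_i=\{t\in\R:x+tY_i\in E_L\},
\]
which almost surely have positive measure. Hypothesis (a) is clear, and (b) follows from Fubini's theorem.

The density of $Y$ is at most twice the Gaussian density, so $K(Y)\lesssim1$. Since $Y_i\in L$, the projection of $L_\delta(a_L)$ to $Y_i^\perp$ has measure $\lesssim\delta^{d-k}$. Fubini's theorem therefore gives
\[
\E\big(|S_i|^{-1}\,\big|\,Y\big)\lesssim|Y_i|\,\delta^{d-k}/|E_L|\lesssim|Y_i|/\lambda .
\]
Moreover $D(u_i|x,Y)=\E\log|S_i|^{-1}\le\log\E|S_i|^{-1}$, and $\E\log(1+u_i^2)\lesssim1$ because $|u_i|\le3/|Y_i|$. Thus (c) and (d) hold with $\ell=\log\frac1\lambda+B$, for a large constant $B=B(d,k)$. After enlarging $B$ we also have
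\[
h_0\ge\log\frac1{|E|},\qquad h_k=\E\log\frac1{|E_L|}\le(d-k)\log\frac1\delta+\ell .
\]

Apply Proposition \ref{step} with $m=m_{k-j}$ for $j=0,\ldots,k-1$. Every ratio is at least $2$, so the errors sum geometrically and $h_0\le h_k/\Lambda+2A_0d\ell$. This gives \eqref{rwt}.
\end{proof}

The proof of Proposition \ref{step} rests on the next lemma. Informally, if $s$ independent vectors all bear the same relation to $Z$, then a few vectors sampled independently given $Z$ are almost independent without $Z$.

\begin{lem}\label{copies}
Let $v_1,\ldots,v_s\in\R^d$ have finite logarithmic moments, and suppose that the law of $(W,Z,v_i)$ does not depend on $i$. Given $(W,Z)$, let $y_1,\ldots,y_m$ be independent samples from the conditional law of $v_1$. Then
\[
D(y_1,\ldots,y_m|W)\le\frac ms\,D(v_1,\ldots,v_s|W)+\frac{m(m-1)}{2s}\,I(Z;v_1|W).
\]
\end{lem}

\begin{proof}
We may take $(y_1,\ldots,y_m)$ to be independent of $V=(v_1,\ldots,v_s)$ given $(W,Z)$. Fix $n\le m$ and write $y_{<n}=(y_1,\ldots,y_{n-1})$. For each $i$, the triple $(W,y_{<n},v_i)$ has the same law as $(W,y_{<n},y_n)$. By superadditivity,
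\begin{align*}
s\,D(y_n|y_{<n},W)=\sum_{i=1}^sD(v_i|y_{<n},W)&\le D(V|y_{<n},W)\\
&=D(V|W)+I(V;y_{<n}|W).
\end{align*}
By data processing and \eqref{Isub},
\[
I(V;y_{<n}|W)\le I(Z;y_{<n}|W)\le(n-1)I(Z;v_1|W).
\]
Now sum over $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Put $s=k-j$ and $W=(Y_1,\ldots,Y_j)$. A subscript $W$ on $D$, $K$ or $I$ denotes additional conditioning on $W$.

\emph{Step 1: a common parameter.} Let $u$ be a Cauchy variable independent of everything else. For $j<i\le k$ put
\[
w_i=u_i/u,\qquad v_i=w_iY_i,\qquad\text{so that}\quad x+uv_i=x+u_iY_i .
\]
Write $v=v_{j+1}$. By (b) and the independence of $u$,
\begin{equation}\label{point}
D_W(x+uv\,|\,u)=h_j .
\end{equation}
We have $K(u,u_i|x,Y)\le\ell$, so Lemma \ref{rational}(c) gives $K(u,w_i|x,Y)=O(\ell)$. Together with \eqref{IK}, this implies
\begin{gather}
I_W(u;v|x)\le K(u|x,Y,w_{j+1})=O(\ell),\label{uv}\\
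D_W(x|v)\le D_W(x|Y_{j+1},w_{j+1})\le h_{j+1}+O(\ell).\notag
\end{gather}
Hence
\begin{equation}\label{J}
J:=I_W(x,u;v)=I_W(x;v)+I_W(u;v|x)\le h_{j+1}-h_j+O(\ell).
\end{equation}

Let $V$, $w$ and $Y'$ be the $s$-tuples formed by the $v_i$, $w_i$ and $Y_i$ with $i>j$. The $w_i$ are independent given $(u,x,Y)$, so $I_W(Y';w)\le K(w|u,x,Y)=O(s\ell)$. By (d), \eqref{DK} and Lemma \ref{rational}(a),
\begin{equation}\label{V}
D_W(V)\le D_W(V|w)=D_W(Y')+I_W(Y';w)-d\sum_{i>j}\E\log|w_i|\le O(sd\ell).
\end{equation}
In particular $D_W(v)\le O(d\ell)$, by superadditivity and (a). In the other direction, Lemma \ref{rational}(a) applied to $w_{j+1}$ and to each coordinate of $Y_{j+1}$ shows that $\E\log\gamma(v)=O(d\ell)$. So by \eqref{DK},
\begin{equation}\label{v}
|D_W(v)|=O(d\ell).
\end{equation}

\emph{Step 2: several lines through $x$.} Given $(W,x,u)$, let $y_1,\ldots,y_m$ be independent samples from the conditional law of $v$. By (a), Lemma \ref{copies} applies with $Z=(x,u)$. With \eqref{V} it gives
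\begin{equation}\label{Theta}
\Theta:=D_W(y_1,\ldots,y_m)\le\frac{m(m-1)}{2s}J+O(d\ell).
\end{equation}
Let $\omega=(y_2-y_1,\ldots,y_m-y_1)$ and $\Omega=D_W(\omega)$, with $\Omega=0$ if $m=1$. The map $(y_1,\ldots,y_m)\mapsto(y_1,\omega)$ preserves volume. Using superadditivity and \eqref{v}, we obtain
\begin{equation}\label{dir}
D_W(y_1|\omega)=\Theta-\Omega,\qquad \Omega\le\Theta+O(d\ell).
\end{equation}
Next, $D_W(y_1,\ldots,y_m|x)\le D_W(y_1,\ldots,y_m|x,u)=m(D_W(v)+J)$, and so
\begin{equation}\label{line}
D_W(x,y_1|\omega)\le h_j+mJ-\Omega+O(d\ell).
\end{equation}
Since $K_W(u|x)=0$, it follows from \eqref{Isub} and \eqref{uv} that
\begin{equation}\label{slope}
K_W(u|x,y_1,\omega)=I_W(u;y_1,\ldots,y_m|x)=O(\ell).
\end{equation}
In particular $D_W(\omega|u)\le\Omega+O(\ell)$, by \eqref{IK}.

The tuple $(x+uy_1,\ldots,x+uy_m)$ is the image of $(x+uy_1,\omega)$ under a matrix of determinant $u^{m-1}$. By Lemma \ref{rational}(b), superadditivity and \eqref{point}, we get $D_W(x+uy_1,\omega|u)\ge mh_j-O(d\ell)$. Therefore
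\begin{equation}\label{slice}
D_W(x+uy_1|u,\omega)\ge mh_j-\Omega-O(d\ell).
\end{equation}

\emph{Step 3: the inequality for lines.} Apply \eqref{adm} to $(x,y_1,u)$, conditioned on $(W,\omega)$. By \eqref{dir}--\eqref{slice},
\[
C(mh_j-\Omega)\le(h_j+mJ-\Omega)+(C-2)(\Theta-\Omega)+O(d\ell).
\]
Rearranging, and then using \eqref{dir} and \eqref{Theta},
\begin{align*}
(Cm-1)h_j&\le mJ+(C-2)\Theta+\Omega+O(d\ell)\\
&\le m\Big(1+\frac{(C-1)(m-1)}{2s}\Big)J+O(d\ell).
\end{align*}
Thus $(r(C,m,s)-1)h_j\le J+O(d\ell)$, and \eqref{J} completes the proof.
\end{proof}

\section{An entropy bound for lines}\label{lines}

Inequality \eqref{adm} is an entropy counterpart of a mixed-norm estimate for the x-ray transform. The range $C<1+\sqrt2$ corresponds to \cite[Theorem 1.2]{o3}. For discrete variables and specially chosen finite sets of rational slopes, the range $C<\rho$ follows from \cite{kt} and \cite{pz}. We cannot choose our slopes, so we give a direct proof. The chain of three lines and the resulting recursion for $C$ come from the advanced iteration of \cite{kt}.

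\begin{prop}\label{KT}
The number $2$ is admissible. If $C$ is admissible, then so is
\[
\widetilde C=\frac{3C^2+2C-2}{C^2+C}.
\]
Consequently every $C\in[2,\rho)$ is admissible.
\end{prop}

\begin{proof}
Convex combinations of instances of \eqref{adm} show that the admissible numbers form an interval. Also $\widetilde C-C=-(C^3-2C^2-2C+2)/(C^2+C)$ is continuous and positive on $[2,\rho)$. So the last assertion follows from the first two.

Let $x,y,u$ be as in \eqref{adm}. Write $g=(x,y)$, $g(t)=x+ty$ and $\ell=1+K(u|g)$. Given $g$, let $T=(t_1,\ldots,t_6)$ consist of independent samples from the conditional law of $u$, so that $K(T|g)\le6\ell$. A subscript $T$ denotes additional conditioning on $T$. Put
\[
H=D_T(g),\qquad Q=D_T(y),\qquad P=D_T(g(t_i)),
\]
where $P$ does not depend on $i$. These numbers are finite, and
\[
H\le D(g)+6\ell,\qquad Q\le D(y)+6\ell,\qquad P\ge D(g(u)|u).
\]
By Lemma \ref{rational}(b),
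\begin{equation}\label{two}
0\le I_T(g(t_1);g(t_2))=H-2P+O(d\ell).
\end{equation}
Hence $2$ is admissible. Now suppose that $C$ is admissible. It suffices to prove
\begin{equation}\label{goal}
\widetilde CP\le H+(\widetilde C-2)Q+O(d\ell).
\end{equation}

\emph{Step 1: three lines.} Put $g_2=g$, $z_1=g(t_1)$ and $z_2=g(t_2)$. Given $(T,g_2)$, sample $g_1$ from the law of $g$ given $(T,z_1)$, and independently sample $g_3$ from the law of $g$ given $(T,z_2)$. Write $g_i=(x_i,y_i)$. Each $(g_i,T)$ has the law of $(g,T)$, and
\[
g_1(t_1)=g_2(t_1)=z_1,\qquad g_2(t_2)=g_3(t_2)=z_2 .
\]
Given $T$, the sequence $g_1,z_1,g_2,z_2,g_3$ is a Markov chain. The law of $(g,T)$ is symmetric in the $t_i$, so we may define
\begin{equation}\label{e}
e:=I_T(g_1(t_3);g_2(t_4))=I_T(g_2(t_1);g_3(t_6)).
\end{equation}
Indeed, on both sides two conditionally independent lines are joined at one parameter and evaluated at two others. By data processing and \eqref{two}, $e$ is finite.

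Let $S=(t_1,t_2)$ and $U=(t_3,t_4,t_5,t_6)$, so that $K(U|S,g_i)\le4\ell$ for each $i$. The point $z_1$ is a function of $(S,g_2)$ and also of $(S,g_1)$. The Markov property and \eqref{IK} therefore give
\[
I(U;g_1|S,g_2)\le I(U,g_2;g_1|S,z_1)=I(U;g_1|S,z_1)\le4\ell .
\]
In the same way $I(U;g_3|S,g_1,g_2)\le4\ell$. Hence
\begin{equation}\label{free}
K(U|S,g_1,g_2,g_3)\le12\ell .
\end{equation}

\emph{Step 2: use of the hypothesis.} Put $\sigma=H+(C-2)Q-CP$. Let $3\le n\le6$, and let $T'$ be a $5$-tuple, containing $t_1$ and $t_2$, such that $T\mapsto(T',t_n)$ is birational. Let $\omega\in\R^d$ be a function of $(g_1,g_2,g_3,T')$ with a finite logarithmic moment. We claim that if $D_T(\omega|g_i)<\infty$, then
\begin{equation}\label{test}
C\,D_T(\omega|g_i(t_n))\le\sigma+(C-1)D_T(\omega|g_i)+D_T(\omega)+O(d\ell).
\end{equation}

By \eqref{free} and Lemma \ref{rational}(c),
\[
K(t_n|g_i,\omega,T')\le K(t_n|g_1,g_2,g_3,T')=O(\ell).
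\]
Apply \eqref{adm} to $(x_i,y_i,t_n)$, conditioned on $(\omega,T')$. Conditioning the entropies on the right on $t_n$ as well can only increase them, so
\[
C\,D_T(g_i(t_n)|\omega)\le D_T(g_i|\omega)+(C-2)D_T(y_i|\omega)+O(d\ell).
\]
Since $I_T(y_i;\omega)\le I_T(g_i;\omega)$, this yields
\[
C\,I_T(g_i(t_n);\omega)\le\sigma+(C-1)I_T(g_i;\omega)+O(d\ell).
\]
Substituting $I_T(X;\omega)=D_T(\omega|X)-D_T(\omega)$ gives \eqref{test}.

\emph{Step 3: two choices of $\omega$.} Define
\[
\kappa=\frac{t_2-t_1}{t_4-t_1},\qquad\theta=(1-\kappa)(t_3-t_1),\qquad
\kappa'=\frac{t_6-t_2}{t_5-t_2},\qquad\eta=(1-\kappa')\theta .
\]
Expanding the first line below about $z_1$ and the second about $z_2$, one checks that
\begin{align}
\nu&:=g_2(t_2)+\theta y_1=\kappa\,g_2(t_4)+(1-\kappa)\,g_1(t_3),\label{nu}\\
\mu&:=g_3(t_6)+\eta y_1=\kappa'g_3(t_5)+(1-\kappa')\,\nu.\label{mu}
\end{align}
By Lemma \ref{rational}(b), the Markov property, \eqref{two} and \eqref{e}, the following relations hold up to errors $O(d\ell)$:
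\begin{align*}
D_T(\nu|g_1)&=D_T(z_2|z_1)=H-P,\\
D_T(\nu|g_1(t_3))&=D_T(g_2(t_4)|g_1(t_3))=P+e,\\
D_T(\mu|g_3)&=D_T(y_1|g_3)\le Q+I_T(z_1;z_2)=Q+H-2P,\\
D_T(\mu|g_3(t_5))&=D_T(\nu|g_3(t_5))\ge D_T(\nu),\\
D_T(\mu)\le D_T(\mu|g_3(t_6))&=D_T(y_1|g_3(t_6))\le Q+I_T(z_1;g_3(t_6))=Q+e.
\end{align*}

Both $\theta$ and $\eta$ are nonconstant M\"obius functions of $t_4$, so replacing $t_4$ by either of them is a birational change of $T$. We may therefore apply \eqref{test} with $(\omega,i,n)=(\nu,1,3)$ and $T'=(t_1,t_2,\theta,t_5,t_6)$. We may also apply it with $(\omega,i,n)=(\mu,3,5)$ and $T'=(t_1,t_2,t_3,\eta,t_6)$. The results are
\begin{align*}
C(P+e)&\le\sigma+(C-1)(H-P)+D_T(\nu)+O(d\ell),\\
C\,D_T(\nu)&\le\sigma+(C-1)(Q+H-2P)+Q+e+O(d\ell).
\end{align*}
Multiply the first inequality by $C$, add the second, and discard the term $(C^2-1)e\ge0$ on the left. This leaves
\[
(3C^2+2C-2)P\le(C^2+C)H+(C^2-2)Q+O(d\ell),
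\]
which is \eqref{goal}.
\end{proof}

\section{The $L^2$ method}

The passage from $\ma_\delta^{k-1}$ to $\na^k$ is due to Bourgain \cite{bg}. We quote it in the form given in \cite[Proposition 4.1]{o1} and \cite[Proposition 3.1]{o2}.

\begin{prop}\label{L2}
Let $2\le k<d$ and $2\le p<\infty$. If \eqref{M} holds for the pair $(d-1,k-1)$ with some $\alpha<1$, then \eqref{N} holds for the pair $(d,k)$ with the same $p$.
\end{prop}

If $d-k<\Lambda_{k-1}$, then Theorem \ref{plates}(i) supplies this hypothesis for all large $p$. This proves Theorem \ref{main}(i).

For part (ii) we follow \cite{o1} and \cite{o2} in using the remaining dimensions of the plane to reduce $p$. For $M\in G(d,n)$ and $y\in M^\perp$, let $f_M(y)=\int_{y+M}f$. Christ \cite[Theorem A]{ch} proved that for $1\le n<d$ and $q=d+1$,
\begin{equation}\label{christ}
\Big(\int_{G(d,n)}\int_{M^\perp}|f_M(y)|^q\,dy\,dM\Big)^{1/q}\lesssim\|f\|_{L^{q/(n+1)}(\R^d)} .
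\end{equation}
For $f$ supported in the unit ball, interpolation with the $L^\infty$ bound extends this to all $q\ge d+1$.

\begin{lem}\label{lower}
Let $1\le n<k<d$ and $d+1\le q<\infty$. If \eqref{N} holds for the pair $(d-n,k-n)$ with exponent $q$, then
\[
\|\na^kf\|_{L^q(G(d,k))}\lesssim\|f\|_{L^{q/(n+1)}(\R^d)}.
\]
\end{lem}

\begin{proof}
We may assume $f\ge0$. Choose $M$ uniformly in $G(d,n)$, and then $M'$ uniformly among the $(k-n)$-dimensional subspaces of $M^\perp$. By invariance, $M\oplus M'$ has law $\gra$. The function $f_M$ is continuous and supported in the unit ball of $M^\perp$, and
\[
\na^kf(M\oplus M')=\na^{k-n}f_M(M').
\]
Take $q$-th powers, integrate in $M'$ using the hypothesis, and then apply \eqref{christ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $A\ge2$ be an integer for which Theorem \ref{plates}(ii) holds, and take $c=A^{-1}b^{-A-5}$. Put
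\[
(d_1,k_1)=(d-j-3,\,k-j-3),\qquad(d_0,k_0)=(d_1-A,\,k_1-A).
\]
The assumption $d\le c\,b^{k-j}$ says that $Ad\le b^{k_0-2}$. Hence $k_0\ge3$ and $Ad\,b^{-(k_0-1)}<1$. Theorem \ref{plates}(ii) for the pair $(d_0-1,k_0-1)$ and Proposition \ref{L2} now give \eqref{N} for $(d_0,k_0)$ with every finite exponent $q\ge Ad$.

Apply Lemma \ref{lower} in $\R^{d_1}$ with $n=A$ and $q=(A+1)(d+1)$. After H\"older's inequality on the Grassmannian, this gives \eqref{N} for $(d_1,k_1)$ with exponent $d+1$. Apply the lemma again in $\R^d$ with $n=j+3$ and $q=d+1$. We find that $\na^k$ maps $L^{p_1}$ to $L^{d+1}$, where $p_1=\frac{d+1}{j+4}$. In particular \eqref{N} holds for $p=p_1$.

For $p>p_1$, H\"older's inequality gives $(\na^kf)^{p/p_1}\lesssim\na^k(|f|^{p/p_1})$, so \eqref{N} holds for these exponents too. Finally, $p_1\le\frac{d-1}{2+j}$ because $j+3\le d$.
\end{proof}

\end{document}
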